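\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\charac}{char}
\newcommand{\SLn}{\mathrm{SL}_n}
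\newcommand{\PGLn}{\mathrm{PGL}_n}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\ee}{\mathbf{e}}

\begin{document}

\title{Non-archimedean topological mirror symmetry at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Maneval proved that moduli spaces of $\SLn$ and $\PGLn$ Higgs bundles of arbitrary degrees have the same gerbe-twisted $p$-adic volume, provided that $p\nmid n$, the curve has good reduction and the $n$-torsion of its Jacobian is rational. We remove these hypotheses and extend the identity to all pairs of Langlands dual semisimple groups and all central twists. Over a finite extension of $\QQ_p$, no prime is excluded. At bad primes the canonical measures match exactly when the Higgs fields are adjoint on one side and coadjoint on the other. For $\SLn$ and $\PGLn$ with $n\geq3$ we also treat local fields whose characteristic divides $n$.
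\end{abstract}

\maketitle

\section{Introduction}

\subsection{Mirror symmetry for Higgs bundles}
Let $C$ be a curve of genus $g$ with a line bundle $D$. The moduli spaces of $D$-valued Higgs bundles for a semisimple group $G$ and for its Langlands dual $\hat G$ are fibred over the same affine space,
\[ M_G\longrightarrow \Aa\longleftarrow M_{\hat G}, \]
and their generic fibres are dual. This is due to Hausel and Thaddeus \cite{HT} for $\SLn$ and $\PGLn$, and to Donagi--Pantev \cite{DP} and Chen--Zhu \cite{CZ} in general. Hausel and Thaddeus predicted an equality of twisted stringy Hodge numbers in degrees prime to $n$. Groechenig, Wyss and Ziegler \cite{GWZa} deduced it from an equality of $p$-adic integrals, and Maulik and Shen \cite{MS} gave another proof.

Using the measure of \cite{COW}, Maneval \cite[Theorem 1.1]{Man} extended this equality of integrals to all degrees, under the name of non-archimedean topological mirror symmetry. That theorem concerns a smooth curve over the ring of integers $\Oo_F$ of a $p$-adic field. It assumes that $p\nmid n$ and that $\mu_n$ and $\Pic^0_C[n]$ are constant. For general groups, related identities appear in \cite{GWZb} over the anisotropic locus, and in the work of Gratien and Pig\'e \cite{GP} for truncated Hitchin fibrations. There the curve is defined over a finite field of large characteristic.

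In all these works the two measures are compared through an isogeny of degree prime to $p$. We show that neither tameness nor good reduction is needed.

\subsection{Non-archimedean topological mirror symmetry}\label{intro results}
Let $F$ be a non-archimedean local field and $C$ a smooth, projective, geometrically connected curve over $F$. Throughout, $\deg D\geq\max(1,g)$. For $g\geq 2$ this includes $D=K_C$ and $\deg D>2g-2$. We write $\ee(x)=\exp(2\pi ix)$.

All moduli spaces are restricted to the open part of $\Aa$ where the spectral curve, or for general $G$ the cameral curve, is smooth. For a Borel set $\Omega\subset\Aa(F)$ we write $M(\Omega)$ for the $F$-points above $\Omega$. We call $\Omega$ \emph{integrable} if these sets have finite volume on both sides. Compact subsets of the smooth locus are integrable, so the theorems below are equalities of measures on that locus. If $\charac F=0$, and $D=K_C$ or $\deg D>2g-2$, then every bounded $\Omega$ is integrable (Proposition \ref{finite}).

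We start with $\SLn$ and $\PGLn$. An $F$-point $x$ of $M^L_{\SLn}$ has an obstruction $\alpha(x)\in\Br(F)$ to being represented by a vector bundle, and we set $f_\alpha(x)=\ee(\inv\alpha(x))$. An $F$-point $y$ of $M^e_{\PGLn}$ has a Brauer class $b(y)\in\Br(C)$, which can be paired with line bundles on $C$.

\begin{theorem}[Theorem \ref{typeA}]\label{thm1}
Let $F$ be any non-archimedean local field, $n\geq2$, $L\in\Pic(C)$ and $e\in\ZZ$. Put $L'=L\otimes D^{n(n-1)/2}$ and $e'=e+\frac{n(n-1)}2\deg D$. For every integrable $\Omega$,
\[ \int_{M^L_{\SLn}(\Omega)}f_\alpha^{e'}\ \mu_{\mathrm{can}}=\int_{M^e_{\PGLn}(\Omega)}\ee(-\langle b,L'\rangle)\ \mu_{\mathrm{can}}. \]
\end{theorem}

Under the hypotheses of \cite{Man}, and for $\Omega=\Aa(\Oo_F)$, this is the main theorem of that paper, up to sign conventions for Brauer classes (Remark \ref{compare}).

Now let $G$ be any split semisimple group. Let $Z$ and $\hat Z$ be the centres of the simply connected covers of $G$ and $\hat G$. The cup product gives a perfect pairing between the finite groups
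\[ H=H^2(C,Z)\qquad\text{and}\qquad \hat H=H^2(C,\hat Z). \]
A Higgs bundle has a characteristic class $w\in H$, respectively $\hat w\in\hat H$, which we call its \emph{flux}. For $\PGLn$ it determines both the degree and the Brauer class. Each $v\in H$ defines a stack $\Mm^v_G$ of twisted $G$-Higgs bundles (\S\ref{gerbes}). We equip it with the canonical measure $\mu_G$ for Higgs fields in the lattice $\fg=\Lie G$. On the dual side we use the canonical measure $\mu_{\hat G}$ for Higgs fields in the \emph{coadjoint} lattice $\hat\fg^*$.

\begin{theorem}[Non-archimedean topological mirror symmetry, Theorem \ref{main}]\label{thm2}
Let $F$ be a finite extension of $\QQ_p$, for any prime $p$. For all $v\in H$, all $\hat v\in\hat H$ and every integrable $\Omega$,
\[ \int_{\Mm_G^v(\Omega)}\ee(\langle w-v,\hat v\rangle)\ \mu_G=\int_{\Mm_{\hat G}^{\hat v}(\Omega)}\ee(-\langle v,\hat w\rangle)\ \mu_{\hat G}. \]
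The same holds if $\charac F$ is greater than twice the Coxeter number of each simple factor of $G$.
\end{theorem}

The identity also holds for quasi-split forms of $G$ over $C$ (Theorem \ref{outer}).

\subsection{Refinements and limits}
One can prescribe the degrees on both sides (Corollary \ref{degrees}). For simply laced groups the symmetry takes the following form, an arithmetic analogue of the $S$-duality formula of Vafa and Witten \cite{VW}.

\begin{corollary}[Corollary \ref{fourier}]
Let $G$ be adjoint and simply laced, and let $\mathrm{Vol}(v)$ be the volume of the set of Higgs bundles above $\Omega$ with flux $v$. Then $\mathrm{Vol}$ is its own Fourier transform on $H$.
\end{corollary}

Some questions remain. If $F$ itself has small positive characteristic, we treat only $\SLn$ and $\PGLn$. For $g\geq2$ and $\deg D\geq 2g-2$, Theorem \ref{thm1} has one vacuous case, namely $n=2=\charac F$, where no spectral curve is smooth. Integrability near the discriminant is proved only for split groups in characteristic zero. Finally, we give no cohomological interpretation of the integrals at wild primes or for bad reduction.

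\subsection{About the proof}
The first ingredient is an arithmetic form of $SYZ$ duality.

\begin{proposition}[$SYZ$-type symmetry, Proposition \ref{SYZ1}]
Let $a\in\Aa(F)$ have a smooth cameral curve. The fluxes of the $F$-points of the two adjoint Hitchin fibres over $a$ form subgroups $\Lambda_a\subset H$ and $\hat\Lambda_a\subset\hat H$, and each is the annihilator of the other.
\end{proposition}

We deduce it from a Verdier duality between the Tate modules of the two regular centralisers. This duality is a sheaf-theoretic counterpart of the results of \cite{DP,CZ}; see also \cite{Der} for central twists and \cite{HS} for tori over $p$-adic function fields.

The second ingredient is that dual fibres have the same volume. The Killing form gives an isogeny between them, whose degree may be divisible by $p$. We compute its index on rational points with Tate's Euler characteristic formula, and its Jacobian with the Kostant section. The two factors cancel.

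We then conclude by orthogonality of characters, as in \cite{GWZa,Man}. When both fibres have rational points, we show that the two integrands are equal to the same root of unity. Phases of this kind also occur in \cite{GP}.

\subsection{Organisation of the article}
Section \ref{prelim} recalls the Hitchin fibration and defines fluxes. Section \ref{secSYZ} contains the duality statements. In Section \ref{secTMS} we construct and compare the measures and prove Theorem \ref{thm2}. Section \ref{secA} proves Theorem \ref{thm1} by an argument with spectral curves, valid in every characteristic.

\section{Preliminaries}\label{prelim}

We write $|\cdot|$ for the normalised absolute value of $F$, extended to an algebraic closure $\bar F$, and $\bar C=C_{\bar F}$. If a homomorphism $u$ has finite kernel and cokernel, we put $[u]=\#\coker u/\#\ker u$. Until the end of Section \ref{secTMS}, $\charac F$ is zero or greater than twice the Coxeter number of each simple factor of $G$.

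\subsection{Duality on curves over local fields}
Let $\ell\neq\charac F$ be a prime, possibly the residue characteristic. For a constructible $\ZZ_\ell$-complex $\Tt$ on $C$ put $\DD\Tt=R\mathcal{H}om(\Tt,\ZZ_\ell(2))$. Poincar\'e duality on $\bar C$ and Tate's local duality \cite[I.2.3]{Mil} show that the groups $H^i(C,\Tt)$ are finitely generated, that $H^4(C,\ZZ_\ell(2))=\ZZ_\ell$, and that the cup product induces
\begin{equation}\label{PD}
R\Gamma(C,\DD\Tt)\simeq R\Hom(R\Gamma(C,\Tt),\ZZ_\ell)[-4].
\end{equation}
For a constructible complex $\Kk$ killed by an integer invertible in $F$, put $\Eu(C,\Kk)=\prod_i\#H^i(C,\Kk)^{(-1)^i}$, and similarly on $\bar C$. Tate's formula \cite[I.2.8]{Mil} and the Hochschild--Serre spectral sequence give
\begin{equation}\label{Euler}
\Eu(C,\Kk)=|\Eu(\bar C,\Kk)|.
\end{equation}

\subsection{Notations for root data}
We regard $G$ and $\hat G$ as pinned groups over $\ZZ$, with Lie algebras $\fg$ and $\hat\fg$. Let $T\subset G$ be the maximal torus, $r$ its rank, $R$ the set of roots and $W$ the Weyl group. With the usual notation for (co)root and (co)weight lattices,
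\[ Q^\vee\subset X=X_*(T)\subset P^\vee,\qquad Q\subset \hat X=X^*(T)\subset P. \]
Thus $Z=(P^\vee/Q^\vee)(1)$ and $\hat Z=(P/Q)(1)$, and the centre of $G$ is $Z_G=(P^\vee/X)(1)$. Put $\ft=X\otimes F$ and $\hat\ft=\ft^*$.

Let $\kappa$ be the Killing form of $\fg$. We also write $\kappa\colon X\to\hat X$ for the induced map, and $\det\kappa$ for the order of its cokernel. We have $\kappa(\alpha^\vee)=q_\alpha\alpha$, where $q_\alpha=\frac12\kappa(\alpha^\vee,\alpha^\vee)$ is a positive integer. Put
\[ c=\prod_{\alpha>0}q_\alpha,\qquad \Delta=c^2\det\kappa. \]
Our assumption on the characteristic makes $2\Delta$ and $\#Z$ invertible in $F$.

Let $\hat\kappa$ be the invariant form on $\hat\fg_F$ which restricts to $\kappa^{-1}$ on $\hat\ft$. For Chevalley root vectors we have $\kappa(e_\alpha,e_{-\alpha})=q_\alpha$ and $\hat\kappa(e_{\alpha^\vee},e_{-\alpha^\vee})=q_\alpha^{-1}$. So the Gram determinants in Chevalley bases are
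\begin{equation}\label{gram}
\operatorname{disc}(\fg,\kappa)=\pm\Delta,\qquad \operatorname{disc}(\hat\fg,\hat\kappa)=\pm\Delta^{-1}.
\end{equation}
We use these forms to identify $\fg_F$ and $\hat\fg_F$ with their duals.

\subsection{Hitchin fibration and cameral curves}\label{hitchin}
A choice of homogeneous invariants makes $\fc=\ft/W$ a graded vector space $\bigoplus_{i\geq2}\fc_i$. There are Chevalley maps $\varphi\colon\fg_F\to\fc$ and $\hat\varphi\colon\hat\fg_F=\hat\fg_F^*\to\fc$, with $\hat\varphi(\kappa x)=\varphi(x)$ for $x\in\ft$. For regular $x\in\fg_F$, Kostant's theorem \cite{Kos} gives an exact sequence
\begin{equation}\label{kostant}
0\longrightarrow\fc^*\xrightarrow{\ d\varphi^t\ }\fg_F\xrightarrow{\ \ad x\ }\fg_F\xrightarrow{\ d\varphi\ }\fc\longrightarrow0.
\end{equation}
Put $\fc_D=\bigoplus\fc_i\otimes D^i$, $\Aa=H^0(C,\fc_D)$ and $\fj=\fc_D^*\otimes D$. Then $H^1(C,\fc_D)=H^0(C,\fj)=0$ and
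\[ m:=\dim H^1(C,\fj)=r(g-1)+\tfrac12\#R\cdot\deg D. \]
Let $\Aa^\diamond\subset\Aa$ be the open set where the discriminant $\prod_{\alpha\in R}\alpha$ has simple zeros on $\bar C$. Let $h\colon M\to\Aa^\diamond$ be the moduli stack of Higgs bundles $(E,\theta)$ for the \emph{adjoint} group $G_{\ad}$. Here $\theta\in H^0(C,V\otimes D)$, where $V$ is the adjoint bundle of $E$. Define $\hat M\to\Aa^\diamond$ in the same way from $\hat G$.

We use the following standard facts for $a\in\Aa^\diamond(F)$; see \cite{Fal,DG} and \cite[\S\S2.1--2.4, 4.3, 4.7]{Ngo}.
\begin{enumerate}
\item The cameral cover $\pi\colon\tilde C\to C$ is a smooth, geometrically connected $W$-cover. Each non-trivial inertia group is generated by a reflection $s_\alpha$. For a $W$-orbit $O\subset R$, there are $\#O\cdot\deg D$ geometric branch points of type $\alpha\in O$.
\item Higgs fields over $a$ are everywhere regular, and any two Higgs bundles over $a$ are \'etale locally isomorphic. For the group $G$, their automorphism sheaf is the smooth group scheme
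\[ J_X=\{t\in(\pi_*T)^W:\ \alpha(t(y))=1\text{ whenever }s_\alpha(y)=y\}. \]
\item The stack of $J_X$-torsors is smooth and proper, with automorphism group $Z_G$. Hence $H^0(C,J_X)=Z_G(F)$, and $H^1(C,J_X)$ is a compact $F$-analytic group with Lie algebra $H^1(C,\Lie J_X)$. The stack $M$ is an algebraic space, and $h$ is smooth and proper.
\item There is a Kostant section, defined and everywhere regular over all of $\Aa$. Its underlying $G_{\ad}$-torsor is $E_0=\rho^\vee(D)$, with $V=\bigoplus\fg_i\otimes D^i$, where $\fg_i$ is the part of $\fg_F$ of height $i$. Over $a=0$ its Higgs field is the regular nilpotent element $x_-\in\fg_{-1}$ given by the pinning.
\end{enumerate}
For an everywhere regular Higgs field, \eqref{kostant} gives an exact sequence
\begin{equation}\label{four}
0\longrightarrow\fj\longrightarrow V\xrightarrow{\ \ad\theta\ }V\otimes D\longrightarrow\fc_D\longrightarrow0 .
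\end{equation}
It identifies $\Lie J_X$ with $\fj$ and induces the tangent sequence $0\to H^1(C,\fj)\to TM\to\Aa\to0$ of $h$.

\subsection{Gerbes and fluxes}\label{gerbes}
By \eqref{PD}, the natural pairing $P^\vee/Q^\vee\times P/Q\to\QQ/\ZZ$ induces a perfect pairing $\langle\,,\rangle\colon H\times\hat H\to\QQ/\ZZ$. Put
\[ H_G=\ker(H\to H^2(C,Z_G)),\qquad H_{\hat G}=\ker(\hat H\to H^2(C,Z_{\hat G})). \]
The group $H_G$ is the image of $H^2(C,(X/Q^\vee)(1))$, and $X/Q^\vee$ is dual to $P/\hat X$. Therefore
\begin{equation}\label{Hperp}
H_{\hat G}=H_G^\perp.
\end{equation}

\begin{definition}[Flux]
For a $G_{\ad}$-torsor $E$ on $C$, let $\partial E\in H$ be the obstruction to lifting $E$ to the simply connected cover. The \emph{flux} of $(E,\theta)$ is $w=\partial E-\partial E_0$. The flux $\hat w\colon\hat M(F)\to\hat H$ is defined in the same way.
\end{definition}

The shift by $\partial E_0$ plays the role of the shifted degrees $d'$ and $e'$ of \cite{Man}. The Kostant section identifies $h^{-1}(a)(F)$ with $H^1(C,J_{P^\vee})$. By the twisting formula for central extensions, $w$ then becomes the connecting homomorphism of
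\begin{equation}\label{central}
0\longrightarrow Z\longrightarrow J_{Q^\vee}\longrightarrow J_{P^\vee}\longrightarrow0.
\end{equation}
We denote its image by $\Lambda_a\subset H$, and define $\hat\Lambda_a\subset\hat H$ likewise.

For $v\in H$, choose a $Z_G$-gerbe on $C$ whose class is the image of $v+\partial E_0$. Let $\Mm_G^v$ classify points $(E,\theta)$ of $M$ together with an equivalence between this gerbe and the gerbe of liftings of $E$ to $G$. For the trivial gerbe one gets ordinary $G$-Higgs bundles of all degrees.

The map $\Mm_G^v\to M$ is \'etale, and $y\in M(F)$ lifts if and only if $w(y)\in v+H_G$. Taking $G$ simply connected, we see that $w$ is locally constant. When lifts exist, they form a torsor under the groupoid of $Z_G$-torsors on $C$. We count points with the inverse order of their automorphism group. So for a measure $\mu$ and a function $\phi$ on $M(F)$,
\begin{equation}\label{groupoid}
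\int_{\Mm_G^v(\Omega)}\phi\ \mu=\frac{\#H^1(C,Z_G)}{\#H^0(C,Z_G)}\int_{\{y\in M(\Omega)\,:\,w(y)\in v+H_G\}}\phi\ \mu .
\end{equation}

\section{\texorpdfstring{$SYZ$}{SYZ}-type mirror symmetries}\label{secSYZ}

Fix $a\in\Aa^\diamond(F)$. Let $i\colon B\to C$ be the branch locus and $U$ its complement. In this section $X$, $X_1$, $X_2$ denote cocharacter lattices of groups isogenous to $G$ or to $\hat G$. The formula in \S\ref{hitchin} attaches to them group schemes $J$, $J_1$, $J_2$, all built from the same cameral cover. A hat denotes passage to the dual root datum.

\subsection{Isogenies of regular centralisers}
Call an injective $W$-equivariant map $f\colon X_1\to X_2$ \emph{admissible} if corresponding roots satisfy
\[ f(\alpha_1^\vee)=q_\alpha(f)\,\alpha_2^\vee,\qquad \alpha_2\circ f=q_\alpha(f)\,\alpha_1, \]
where the $q_\alpha(f)$ and $\det f=\#\coker f$ are positive integers invertible in $F$. The transpose $\hat f$ is then admissible. We need three examples: multiplication by a positive integer invertible in $F$, the inclusion $Q^\vee\to P^\vee$, and $\kappa$.

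An admissible map induces a homomorphism $f\colon J_1\to J_2$. It is \'etale, because $\Lie J=(\pi_*\Oo_{\tilde C}\otimes X)^W$. Let $\Kk_f$ be the complex $[J_1\to J_2]$, placed in degrees $0$ and $1$.

\begin{lemma}\label{GOS}
The complex $\Kk_f$ is constructible, and
\[ \Eu(\bar C,\Kk_f)=(\det f)^{2-2g}\prod_{\alpha\in R}q_\alpha(f)^{-\deg D}. \]
\end{lemma}

\begin{proof}
On $U$, the complex is a tamely ramified local system of order $\det f$. By Hensel's lemma, its stalks may be computed on the fibres of $J_1$ and $J_2$. At a branch point of type $\alpha$, the fibre of $J$ is $\ker(\alpha\colon T\to\GG_m)\times\GG_a$. The map $f$ is bijective on $\GG_a$ and induces the $q_\alpha(f)$-th power map on $T/\ker\alpha=\GG_m$. By the snake lemma, the stalk has finite cohomology with $\#H^0/\#H^1=\det f/q_\alpha(f)$. Now apply the Grothendieck--Ogg--Shafarevich formula and count the branch points.
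\end{proof}

\subsection{Duality of Tate modules}
Fix a prime $\ell\neq\charac F$ and put $\Tt(J)=R\varprojlim_k\Kk_{\ell^k}$, where the limit is taken on the pro-\'etale site \cite{BS}. This is the derived $\ell$-adic completion of $J[-1]$. It is a constructible $\ZZ_\ell$-complex whose reduction modulo $\ell^k$ is $\Kk_{\ell^k}$. On $U$ it is the lisse sheaf attached to the $W$-module $X\otimes\ZZ_\ell(1)$.

\begin{proposition}\label{verdier}
The duality between $X$ and $\hat X$ on $U$ extends uniquely to an isomorphism $\Tt(\hat J)\simeq\DD\Tt(J)$ on $C$. Under these isomorphisms, $\hat f$ is the dual of $f$.
\end{proposition}

\begin{proof}
Let $x$ be a geometric branch point, of type $\alpha$. Say that a complex $\Tt$ is \emph{good} at $x$ if the following hold: $i_x^*\Tt$ lies in degrees $0$ and $1$, with $H^0$ free and $H^1$ finite, and $i_x^!\Tt$ lies in degree $2$. In that case put
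\[ s_x(\Tt)=H^1(i_x^*\Tt),\qquad t_x(\Tt)=H^2(i_x^!\Tt)_{\mathrm{tors}}. \]
Ignoring Tate twists, we have $i_x^*\DD\Tt=R\Hom(i_x^!\Tt,\ZZ_\ell)[-2]$, and the same with $*$ and $!$ exchanged. So $\DD$ preserves goodness and exchanges $s_x$ and $t_x$, up to Pontryagin duality.

We check that $\Tt(J)$ is good. Its stalk has $H^0=T_\ell(\ker\alpha)$ and $H^1=\pi_0(\ker\alpha)\otimes\ZZ_\ell$. In particular $s_x=0$ if $\alpha$ is primitive in $\hat X$.

For the costalk, let $\Oo_x$ be the henselian local ring of $\bar C$ at $x$ and $K_x$ its fraction field. Tori have no higher cohomology over the $C_1$-field $K_x$. Hence $i_x^!J=\Phi[-1]$, with $\Phi=J(K_x)/J(\Oo_x)$. The valuation at a point of $\tilde C$ above $x$ maps $\Phi$ to $X$, and the kernel embeds in the finite group $T^{s_\alpha}/\ker\alpha$. So $\Phi$ is finitely generated and $i_x^!\Tt(J)=(\Phi\otimes\ZZ_\ell)[-2]$. Moreover $T^{s_\alpha}=\ker(\alpha^\vee\circ\alpha)$. Thus $t_x=0$ if $\alpha^\vee$ is primitive in $X$.

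Now let $\Tt_1$ and $\Tt_2$ be good at all branch points. There is a triangle
\[ R\Hom_B(i^*\Tt_1,i^!\Tt_2)\longrightarrow R\Hom_C(\Tt_1,\Tt_2)\longrightarrow R\Hom_U(\Tt_1,\Tt_2). \]
The complex $R\Hom(i_x^*\Tt_1,i_x^!\Tt_2)$ lies in degrees $\geq1$, and its $H^1$ is $\Hom(s_x(\Tt_1),t_x(\Tt_2))$. So a morphism $\Tt_1\to\Tt_2$ is determined by its restriction to $U$. Every morphism on $U$ extends if these $\Hom$ groups vanish.

Since $\alpha(\alpha^\vee)=2$, at least one of $\alpha$ and $\alpha^\vee$ is primitive. If $\alpha$ is primitive, then $t_x$ vanishes for both $\Tt(\hat J)$ and $\DD\Tt(J)$. If $\alpha^\vee$ is primitive, then $s_x$ vanishes for both. Hence the isomorphism on $U$ and its inverse both extend. By uniqueness, the extensions are mutually inverse and compatible with $f$.
\end{proof}

The two cases in this proof correspond to the two intermediate extensions with $\ZZ_\ell$-coefficients of \cite[\S3.3]{BBD}.

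Put $A^i(J)=H^i(C,\Tt(J))$. The Kummer sequences give
\[ 0\longrightarrow\varprojlim_k H^{i-1}(C,J)/\ell^k\longrightarrow A^i(J)\longrightarrow T_\ell H^i(C,J)\longrightarrow0. \]
As $H^0(C,J)$ is finite and $H^1(C,J)$ is profinite, we get $A^0(J)=0$ and $A^1(J)=H^0(C,J)\otimes\ZZ_\ell$. The pro-$\ell$ part $S(J)$ of $H^1(C,J)$ is a submodule of $A^2(J)$ with free quotient. By \eqref{PD} and Proposition \ref{verdier}, we have $A^i(J)=0$ for $i>4$ and
\begin{equation}\label{A34}
A^3(J)=\Ext^1(S(\hat J),\ZZ_\ell),\qquad A^4(J)=\Ext^1(A^1(\hat J),\ZZ_\ell).
\end{equation}

\begin{lemma}\label{isotropy}
The cup product $A^2(J)\times A^2(\hat J)\to\ZZ_\ell$ vanishes on $S(J)\times S(\hat J)$, and it induces an isomorphism $A^2(J)/S(J)\simeq\Hom(S(\hat J),\ZZ_\ell)$.
\end{lemma}

\begin{proof}
The group $H^4(C,\ZZ_\ell(2))$ is torsion-free. So the vanishing can be checked after inverting $\ell$ and pulling back to $\tilde C$. The tautological map $\pi^*J\to T$ induces $\pi^*\Tt(J)\to X\otimes\ZZ_\ell(1)$, and likewise for $\hat J$. After inverting $\ell$, all these complexes are sheaves. The maps respect the pairings into $\QQ_\ell(2)$, because they do so above $U$.

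It follows that the cup product of a $J$-torsor and a $\hat J$-torsor pulls back to a sum of classes $c_1(\Ll)\cup c_1(\Ll')$, for line bundles $\Ll$ and $\Ll'$ on $\tilde C$. Each such class is zero, since $\Ll$ and $\Ll'$ can be represented by divisors with disjoint supports.

The resulting map $A^2(J)/S(J)\to\Hom(S(\hat J),\ZZ_\ell)$ is surjective, by \eqref{PD} and because $S(\hat J)$ is a direct summand of $A^2(\hat J)$. Both modules are free, so it remains to compare ranks. The groups $A^i(J)$ are finite for $i\neq2$. Hence \eqref{Euler} and Lemma \ref{GOS} give
\[ \ell^{\rk A^2(J)}=\Eu(C,\Kk_\ell)=|\ell|^{-2m}. \]
Multiplication by $\ell$ on a compact commutative $F$-analytic group of dimension $m$ has $[\ell]=|\ell|^{-m}$, by change of variables. So $\ell^{\rk S(J)}=\ell^{\rk S(\hat J)}=|\ell|^{-m}$, and the ranks agree.
\end{proof}

For an admissible map $f$, put
\[ z(f)=\frac{[f\colon H^1(C,J_1)\to H^1(C,J_2)]}{[f\colon H^0(C,J_1)\to H^0(C,J_2)]}. \]
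By the long exact sequence of $\Kk_f$, this is well defined and involves only primes $\ell\neq\charac F$.

\begin{proposition}\label{index}
For every admissible $f$ we have $z(f)\,z(\hat f)=\Eu(C,\Kk_f)$.
\end{proposition}

\begin{proof}
We compare $\ell$-parts. The cone of $\Tt(J_1)\to\Tt(J_2)$ is the $\ell$-primary part of $\Kk_f$. So the $\ell$-part of the right-hand side is $\prod_i[f|A^i]^{(-1)^i}$.

If $u$ is a map of finitely generated $\ZZ_\ell$-modules with finite kernel and cokernel, then $[\Hom(u,\ZZ_\ell)]/[\Ext^1(u,\ZZ_\ell)]=[u]$. Thus Lemma \ref{isotropy} and \eqref{A34} give
\[ \frac{[f|A^2]}{[f|A^3]}=[f|S]\cdot[\hat f|S],\qquad [f|A^4]=[\hat f|A^1]^{-1}. \]
The product is therefore $\frac{[f|S]}{[f|A^1]}\cdot\frac{[\hat f|S]}{[\hat f|A^1]}$, which is the $\ell$-part of $z(f)z(\hat f)$.
\end{proof}

\subsection{Two \texorpdfstring{$SYZ$}{SYZ}-type symmetries}

\begin{proposition}[First $SYZ$-type symmetry]\label{SYZ1}
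We have $\hat\Lambda_a=\Lambda_a^\perp$.
\end{proposition}

\begin{proof}
Let $f\colon Q^\vee\to P^\vee$ be the inclusion, so that $\hat f$ is the inclusion $Q\to P$. Then $\Kk_f=Z$ and $\Kk_{\hat f}=\hat Z$. Write $h^i=\#H^i(C,Z)=\#H^{4-i}(C,\hat Z)$. The long exact sequence of \eqref{central} and its analogue for $\hat G$ give
\[ z(f)=\#\Lambda_a\cdot h^0/h^1,\qquad z(\hat f)=\#\hat\Lambda_a\cdot h^4/h^3. \]
By Proposition \ref{index}, $\#\Lambda_a\cdot\#\hat\Lambda_a=h^2=\#H$. It remains to prove that the $\ell$-primary parts are orthogonal.

Let $N=\#Z$, and let $f'\colon P^\vee\to Q^\vee$ be multiplication by $N$, which is admissible. The dual of $J_{Q^\vee}$ is $J_P$, so we can form
\[ \Tt(J_{P^\vee})\otimes^L\Tt(J_P)\xrightarrow{f'\otimes1}\Tt(J_{Q^\vee})\otimes^L\Tt(J_P)\longrightarrow\ZZ_\ell(2)\xrightarrow{1/N}(\tfrac1N\ZZ_\ell/\ZZ_\ell)(2). \]
There is a second morphism with the same source and target. It is given by the connecting maps $\Tt(J_{P^\vee})\to Z\otimes\ZZ_\ell$ and $\Tt(J_P)\to\hat Z\otimes\ZZ_\ell$, followed by the pairing of $Z$ with $\hat Z$.

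The two morphisms agree on $U$, up to an overall sign. The roots of an adjoint group are primitive, so both factors of the source are sheaves and the source lies in degrees $\leq0$. The target is a locally constant sheaf. Hence they agree on $C$, up to the same sign.

Let $y\in H^1(C,J_{P^\vee})$ and $\hat y\in H^1(C,J_P)$. The $\ell$-part of $\langle w(y),\hat w(\hat y)\rangle$ is then $\pm\frac1N(f'y\cup\hat y)$ modulo $\ZZ_\ell$. This is zero by Lemma \ref{isotropy}.
\end{proof}

\begin{proposition}[Second $SYZ$-type symmetry]\label{SYZ2}
The isogeny $\kappa\colon J_X\to J_{\hat X}$ induces the identity of $\fj$ on Lie algebras, and
\[ z(\kappa)=\big|(\det\kappa)^{1-g}\,c^{-\deg D}\big|. \]
\end{proposition}

\begin{proof}
The first claim can be checked at a regular element $x\in\ft$. There $d\varphi$ identifies $\fc^*$ with $\ft^*$. The first map of \eqref{kostant} is then $\kappa^{-1}\colon\ft^*\to\ft$ for $G$, and the identity $\ft^*\to\hat\ft$ for $\hat G$.

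Since $\kappa$ is its own transpose, Proposition \ref{index}, \eqref{Euler} and Lemma \ref{GOS} give $z(\kappa)^2=|(\det\kappa)^{2-2g}c^{-2\deg D}|$.
\end{proof}

\section{A non-archimedean topological mirror symmetry}\label{secTMS}

\subsection{The set-up for integration}\label{setup}
Write $\lambda(V)=\det R\Gamma(C,V)$ and $\delta(V)=\lambda(V\otimes D)\otimes\lambda(V)^{-1}$. Only absolute values will matter, so we ignore signs in determinants. Fix a generator of $\delta(\Oo_C)$ and a rational section $s$ of $D$, with divisor $\Sigma_+-\Sigma_-$. The same choices are used for $G$ and for $\hat G$.

The inclusions $V\subset V(\Sigma_+)\supset V\otimes D$ give
\[ \delta(V)=\det H^0(V(\Sigma_+)|_{\Sigma_+})\otimes\det H^0(V(\Sigma_+)|_{\Sigma_-})^{-1}. \]
Suppose that $\det V$ is trivialised. A basis of $V$ along $\Sigma_\pm$ of determinant $1$ identifies this line with $\delta(\Oo_C)^{\rk V}$, independently of the basis. We obtain a generator $\eta(V)$ of $\delta(V)$, and the construction works in families. Multiplying the trivialising section of $\det V$ by $u$ multiplies $\eta(V)$ by $u^{\deg D}$.

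The determinant of the tangent space of $M$ at $(E,\theta)$ is $\delta(V)$. Chevalley bases trivialise the determinants of the adjoint bundles $V$ and $\hat V$.

\begin{definition}[Canonical measures]
Put $\eta_G=\eta(V)$ on $M$ and $\eta_{\hat G}=\Delta^{\chi(D)}\eta(\hat V)$ on $\hat M$, where $\chi(D)=\deg D+1-g$. The measures $\mu_G$ and $\mu_{\hat G}$ are those of the dual top forms.
\end{definition}

The next lemma justifies the name. For good reduction, these measures come from generators of the canonical bundles of the integral moduli stacks, as in \cite{COW,Man}.

\begin{lemma}\label{integral}
Suppose that $(C,D)$ has a smooth projective model over $\Oo_F$. Choose $s$ with horizontal divisor and an integral generator of $\delta(\Oo_C)$. Consider Higgs bundles on the model, over the ring of integers of a finite extension of $F$. Then $\eta_G$ generates the determinant of the deformation complex $R\Gamma(V\to V\otimes D)[1]$, and $\eta_{\hat G}$ generates that of $R\Gamma(\hat V\to\hat V^*\otimes D)[1]$.
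\end{lemma}

\begin{proof}
The construction of $\eta$ works over the integers, which proves the first claim. For the second, choose a multiple $\psi\colon\hat\fg_{\Oo_F}\to\hat\fg_{\Oo_F}^*$ of $\hat\kappa$ which is integral and non-zero. The cokernel of $\psi\colon\hat V\to\hat V^*$ is filtered by vector bundles on the special fibre. These are associated with representations of a semisimple group, so they have degree $0$.

By Riemann--Roch, $\psi$ therefore maps a generator of $\lambda(\hat V\otimes D)$ to $(\det\psi)^{\chi(D)}$ times a generator of $\lambda(\hat V^*\otimes D)$. So $(\det\psi)^{-\chi(D)}\psi_*\eta(\hat V)$ is a generator. This expression is unchanged when $\psi$ is rescaled. For $\psi=\hat\kappa$ it equals $\pm\eta_{\hat G}$, by \eqref{gram}.
\end{proof}

\begin{proposition}\label{finite}
Suppose that $\charac F=0$, and that $D=K_C$ or $\deg D>2g-2$. Then every bounded Borel subset of $\Aa(F)$ is integrable.
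\end{proposition}

\begin{proof}
By \eqref{groupoid} it suffices to treat $M$, the case of $\hat M$ being the same. Let $\omega$ be the form dual to $\eta_G$. Embed $M$ as a dense open subset of a smooth variety $\bar M$ which is proper over $\Aa$. Preimages of compact sets in $\bar M(F)$ are compact. So it is enough to show that $\omega$ has no pole on $\bar M$, and we may check this over $\mathbb C$.

The space $M$ is open in the stack $[\mathcal R/\mathrm{GL}_N]$ of semistable Higgs bundles, whose good moduli space is proper over $\Aa$ \cite{Fal}, \cite[\S2.8]{Sch}. If $\deg D>2g-2$, deformations are unobstructed and $\mathcal R$ is smooth \cite{BR}. If $D=K_C$, then along its closed orbits $\mathcal R$ has, up to smooth factors, the same formal singularities as $\Hom(\pi_1(C),G_{\ad})$ \cite[\S10]{Sim}. The latter is a complete intersection of the expected dimension with rational singularities \cite{HSS}. In both cases $\omega$ corresponds to an invariant generator $\omega_{\mathcal R}$ of the dualising sheaf of $\mathcal R$, and $\omega_{\mathcal R}$ is regular on a resolution.

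Let $E_1\subset\bar M$ be a prime divisor along which $\omega$ has order $k$. By properness and \cite[Theorem A.8]{AHLH}, the universal Higgs bundle extends as a semistable bundle after a finite extension of the local ring of $E_1$. So there is a smooth variety $M'$, generically finite over $\bar M$, with a divisor $E_1'$ dominating $E_1$ and a compatible map $M'\to\mathcal R$.

The map $\mathrm{GL}_N\times M'\to\mathcal R$ is generically \'etale, and it lifts to the resolution in codimension one. Thus the pullback of $\omega_{\mathcal R}$ is regular. This pullback is the product of $\omega$ with an invariant form on $\mathrm{GL}_N$, so $\omega$ is regular on $M'$. If $\epsilon$ is the ramification index along $E_1'$, this means $\epsilon k+\epsilon-1\geq0$. Hence $k\geq0$.
\end{proof}

\subsection{Volumes of Hitchin fibres}
Put $\LL=\lambda(\fc_D)\otimes\lambda(\fj)^{-1}=\det\Aa\otimes\det H^1(C,\fj)$. For an everywhere regular Higgs bundle $y$, the sequence \eqref{four} gives an isomorphism $\varepsilon_y\colon\delta(V)\to\LL$.

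\begin{lemma}\label{hecke}
Up to sign, $\varepsilon_y(\eta(V))$ is constant on each geometric fibre of $h$.
\end{lemma}

\begin{proof}
Work over $\bar F$, and let $y$ and $y'$ lie over the same point $a$. We first choose an isomorphism $y\simeq y'$ on an open set containing $B\cup\Sigma_\pm$.

The $J$-torsor of isomorphisms has a point over the $C_1$-field $K=\bar F(C)$. By smoothness it has a point over each completed local ring of $\bar C$. The torus $J_K$ is a quotient of a quasi-trivial torus by a torus, and the quotient map is surjective on points over each completion of $K$. So $J_K$ satisfies weak approximation. This gives the required isomorphism.

Now $V$ and $V'$ agree, together with their Higgs fields and trivialised determinants, away from finitely many points $x\notin B\cup\Sigma_\pm$. On the formal disc at such a point, with coordinate $t$, the element $\theta/s$ is regular semisimple. In its root decomposition,
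\[ V=\fj\oplus\bigoplus_\alpha V_\alpha,\qquad V'=\fj\oplus\bigoplus_\alpha t^{\alpha(\nu_x)}V_\alpha \]
for some cocharacter $\nu_x$.

The bundle $V''=V\cap V'$ also fits in a sequence \eqref{four}, with the same outer terms. We have $\delta(V)=\delta(V'')\otimes\delta(V/V'')$. The generator $\eta$ trivialises the last factor by means of $s$, whereas $\varepsilon$ trivialises it by means of $\ad\theta$. So the values of $\varepsilon(\eta)$ for $V$ and $V''$ differ by the determinant of $\ad(\theta/s)$ on $H^0(V/V'')$. The same holds for $V'$. Up to inversion, the ratio of the values for $V$ and $V'$ is therefore
\[ \prod_x\prod_{\alpha\in R}\alpha\big((\theta/s)(x)\big)^{\alpha(\nu_x)}=\prod_x\prod_{\alpha>0}(-1)^{\alpha(\nu_x)}=\pm1.\qedhere \]
\end{proof}

Along the Kostant section, $\varepsilon(\eta_G)$ is a nowhere vanishing regular map from the affine space $\Aa$ to $\LL$. So it is a constant $u_G\in\LL$. By the lemma, $\varepsilon_y(\eta_G)=\pm u_G$ on all of $M$. Define $u_{\hat G}\in\LL$ in the same way.

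\begin{lemma}\label{jacobian}
We have $|u_{\hat G}/u_G|=|(\det\kappa)^{1-g}\,c^{-\deg D}|$.
\end{lemma}

\begin{proof}
We compute over $\bar F$, at the Kostant point above $a=0$. At $x_-$, the sequence \eqref{kostant} is the direct sum of the sequences
\begin{equation}\label{graded}
0\longrightarrow\fc_{1-i}^*\longrightarrow\fg_i\longrightarrow\fg_{i-1}\longrightarrow\fc_i\longrightarrow0\qquad(i\in\ZZ).
\end{equation}
One obtains \eqref{four} by tensoring the $i$-th sequence with $D^i$ and summing. The sequences for $\hat G$ have the same outer terms, so $\dim\fg_i=\dim\hat\fg_i$.

Choose volume elements on the $\fc_i$ and take the dual ones on the $\fc_i^*$. Choose volume elements on the $\fg_i$ so that those of $\fg_i$ and $\fg_{-i}$ are dual under $\kappa$. Do the same for $\hat\fg_i$ and $\hat\kappa$. Finally choose isomorphisms $\fg_i\simeq\hat\fg_i$ preserving the volume elements. Then $V=\hat V$, and the volume elements define a common generator $\eta_0$ of $\delta(V)$. By \eqref{gram},
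\begin{equation}\label{ratio1}
|\eta_G/\eta_0|=|\Delta|^{\deg D/2},\qquad |\eta_{\hat G}/\eta_0|=|\Delta|^{\chi(D)-\deg D/2}.
\end{equation}

A splitting of \eqref{graded} gives an isomorphism $\fc_{1-i}^*\oplus\fg_{i-1}\to\fg_i\oplus\fc_i$. Let $\tau_i$ be its determinant, let $\hat\tau_i$ be the analogue for $\hat G$, and put $\sigma_i=|\hat\tau_i/\tau_i|$. An automorphism $u$ of a vector space $\mathfrak u$ acts on $\lambda(\mathfrak u\otimes D^i)$ by $(\det u)^{\chi(D^i)}$. Hence
\[ |\hat\varepsilon(\eta_0)/\varepsilon(\eta_0)|=\prod_i\sigma_i^{\chi(D^i)}. \]
Up to sign, the sequence of index $1-i$ is the transpose of the sequence of index $i$. So $\sigma_i=\sigma_{1-i}$. Since $\chi(D^i)+\chi(D^{1-i})=2-2g+\deg D$, the product equals $(\prod_i\sigma_i)^{1-g+\deg D/2}$.

Now $\prod_i\tau_i$ is the determinant of \eqref{kostant} at $x_-$. This determinant is an invertible function on the regular locus of $\fg_{\bar F}$, whose complement has codimension at least two. So it is constant. At a regular element $x\in\ft$ it equals
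\[ \pm\operatorname{Jac}(x)^2\Big/\prod_{\alpha\in R}\alpha(x), \]
where $\operatorname{Jac}$ is the Jacobian of $\ft\to\fc$. For $\hat G$ we evaluate at $\kappa x$. The Jacobian is the same up to sign, because $\kappa\colon\ft\to\hat\ft$ is an isometry. The roots of $\hat G$ take the values $\kappa(x,\alpha^\vee)=q_\alpha\alpha(x)$. Therefore $\prod_i\sigma_i=|c|^{-2}$. With \eqref{ratio1} we get
\[ |u_{\hat G}/u_G|=|\Delta|^{1-g}\,|c|^{2g-2-\deg D}=|(\det\kappa)^{1-g}c^{-\deg D}|.\qedhere \]
\end{proof}

Fix a generator of $\det\Aa$, and let $da$ be the corresponding Haar measure on $\Aa(F)$. Dividing $u_G$ by this generator gives a generator of $\det H^1(C,\fj)$. The dual form defines a Haar measure $\nu_G$ on each of the groups $H^1(C,J)$. By Lemma \ref{hecke} and Fubini's theorem, $\mu_G$ is the integral against $da$ of the measures $\nu_G$ on the fibres $h^{-1}(a)(F)=H^1(C,J_{P^\vee})$. The same holds for $\hat G$, with $\nu_{\hat G}=|u_G/u_{\hat G}|\,\nu_G$.

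\begin{proposition}[Equality of volumes]\label{volumes}
For every $a\in\Aa^\diamond(F)$,
\[ \frac{\nu_G(H^1(C,J_X))}{\#H^0(C,J_X)}=\frac{\nu_{\hat G}(H^1(C,J_{\hat X}))}{\#H^0(C,J_{\hat X})}. \]
\end{proposition}

\begin{proof}
The homomorphism $\kappa\colon H^1(C,J_X)\to H^1(C,J_{\hat X})$ is the identity on Lie algebras, so it preserves $\nu_G$ locally. The right-hand side divided by the left-hand side is thus $z(\kappa)\,|u_G/u_{\hat G}|$. This equals $1$ by Proposition \ref{SYZ2} and Lemma \ref{jacobian}.
\end{proof}

\subsection{The non-archimedean topological mirror symmetry}

\begin{theorem}[Non-archimedean topological mirror symmetry]\label{main}
Let $G$ be a split semisimple group. Let $\charac F$ be zero or greater than twice the Coxeter number of each simple factor of $G$. For all $v\in H$, all $\hat v\in\hat H$ and every integrable $\Omega\subset\Aa(F)$,
\[ \int_{\Mm_G^v(\Omega)}\ee(\langle w-v,\hat v\rangle)\ \mu_G=\int_{\Mm_{\hat G}^{\hat v}(\Omega)}\ee(-\langle v,\hat w\rangle)\ \mu_{\hat G}. \]
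\end{theorem}

\begin{proof}
It suffices to compare the integrals over the fibres above a point $a\in\Aa^\diamond(F)$. Since $H^0(C,J_{P^\vee})=0$, there is an exact sequence
\[ 0\to H^1(C,Z_G)\to H^1(C,J_X)\to H^1(C,J_{P^\vee})\xrightarrow{\ w\ }H/H_G . \]
The fibre of $\Mm_G^v$ has an $F$-point if and only if $v\in\Lambda_a+H_G$. In that case, by \eqref{groupoid}, its volume is the left-hand side of Proposition \ref{volumes}, and $w$ is equidistributed in a coset of $\Lambda_a\cap H_G$. The same holds for $\hat G$. By Proposition \ref{SYZ1} and \eqref{Hperp},
\[ (\Lambda_a\cap H_G)^\perp=\hat\Lambda_a+H_{\hat G},\qquad(\hat\Lambda_a\cap H_{\hat G})^\perp=\Lambda_a+H_G. \]
There are four cases.
\begin{itemize}
\item If neither fibre has an $F$-point, both integrals vanish.
\item If only the fibre for $G$ has one, then $\hat v\notin(\Lambda_a\cap H_G)^\perp$. The left-hand integral is a multiple of the sum of a non-trivial character, so it vanishes.
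\item If only the fibre for $\hat G$ has one, the right-hand integral vanishes for the same reason.
\item Suppose that both have one. Let $w$ and $\hat w$ be the fluxes of any two points. Then $\langle w,\hat w\rangle=0$ by Proposition \ref{SYZ1}, and $\langle w-v,\hat w-\hat v\rangle=0$ by \eqref{Hperp}. Hence $\langle w-v,\hat v\rangle=-\langle v,\hat w\rangle$. So the two integrands are the same constant, and we conclude by Proposition \ref{volumes}.\qedhere
\end{itemize}
\end{proof}

\subsection{Refinements}
The \emph{degree} of a class in $H$ is its image in $H^2(\bar C,Z)=P^\vee/Q^\vee$, and similarly for $\hat H$.

\begin{corollary}[Fixed degrees]\label{degrees}
In the situation of Theorem \ref{main},
\[ \sum_{\beta\in H^2(F,Z)}\ \int_{\substack{\Mm_G^{v+\beta}(\Omega)\\ \deg w=\deg v}}\ee(\langle w-v,\hat v\rangle)\ \mu_G=\sum_{\hat\beta\in H^2(F,\hat Z)}\ \int_{\substack{\Mm_{\hat G}^{\hat v+\hat\beta}(\Omega)\\ \deg\hat w=\deg\hat v}}\ee(-\langle v,\hat w\rangle)\ \mu_{\hat G}. \]
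\end{corollary}

\begin{proof}
Apply the theorem to $(v+\beta,\hat v+\hat\beta)$ and multiply by $\ee(\langle\beta,\hat v\rangle)$. As $\langle\beta,\hat\beta\rangle=0$, the integrands become those of the statement, multiplied by $\ee(\langle w-v,\hat\beta\rangle)$ and by $\ee(-\langle\beta,\hat w-\hat v\rangle)$ respectively. Now sum over $\beta$ and $\hat\beta$. By local duality, $H^2(F,\hat Z)$ and $H^2(F,Z)$ are the character groups of the two groups of degrees, and both have order $\#Z$.
\end{proof}

If $G$ is simply laced, the map $\alpha^\vee\mapsto\alpha$ identifies $Q^\vee\subset P^\vee$ with $Q\subset P$. It therefore identifies $H$ with $\hat H$ and $\Lambda_a$ with $\hat\Lambda_a$.

\begin{corollary}[Fourier self-duality]\label{fourier}
Let $G$ be adjoint and simply laced, and let $\Omega$ be integrable. Put $\mathrm{Vol}(v)=\mu_G(\{y\in M(\Omega):w(y)=v\})$. Then
\[ \mathrm{Vol}(v)=\frac1{\sqrt{\#H}}\sum_{u\in H}\ee(\langle u,v\rangle)\,\mathrm{Vol}(u). \]
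\end{corollary}

\begin{proof}
The fibre over $a$ contributes a multiple of the indicator function of $\Lambda_a$. Since $\Lambda_a=\Lambda_a^\perp$, this function is its own Fourier transform.
\end{proof}

\subsection{Outer forms}
Let $\Theta$ be a finite group of automorphisms of the based root datum, of order invertible in $F$. Let $C'\to C$ be an \'etale $\Theta$-torsor. Twisting $G$ and $\hat G$ by $C'$ gives dual quasi-split group schemes over $C$. We choose the linear structure on $\fc$ and the Kostant slices $\Theta$-equivariantly, and twist $Z$, $\hat Z$, $\fc_i$ and $\fg_i$ in the same way. As $\Theta$ acts on $\det\fg$ by signs, $\eta(V)$ is still defined up to sign over $\bar F$. This suffices to define the measures.

\begin{theorem}\label{outer}
The identity of Theorem \ref{main} holds for these quasi-split group schemes.
\end{theorem}

\begin{proof}
The facts of \S\ref{hitchin} hold in this setting \cite{Ngo}, with $\tilde C$ the cameral cover of $C'$ and $W$ replaced by $W\rtimes\Theta$. The curve $\tilde C$ may be disconnected, and $H^0(C,J_X)=H^0(C,Z_G)$. The inertia groups are still generated by reflections, and our three admissible maps are $\Theta$-equivariant. So the proofs of Section \ref{secSYZ} and Lemma \ref{hecke} are unchanged.

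In Lemma \ref{jacobian}, the sequences \eqref{graded} split $\Theta$-equivariantly. By descending induction, $\fg_i\simeq\hat\fg_i$ as $\Theta$-modules, and we may rescale these isomorphisms to preserve the volume elements. An equivariant automorphism $u$ of a $\Theta$-module $\mathfrak u$ still acts by $(\det u)^{\chi(D^i)}$ on $\lambda$ of the twist of $\mathfrak u\otimes D^i$. Indeed, its generalised eigenspaces twist to bundles of degree $0$. So Lemma \ref{jacobian} holds. Proposition \ref{volumes} and the theorem follow as before.
\end{proof}

\section{The groups \texorpdfstring{$\SLn$}{SL(n)} and \texorpdfstring{$\PGLn$}{PGL(n)} in every characteristic}\label{secA}

In this section $F$ is any non-archimedean local field and $n\geq2$. We write $\Pic(Y)$ for the Picard group of a curve $Y$ and $\Pic_Y$ for its Picard scheme. We identify $\Br(F)$ with $\QQ/\ZZ$.

We use two duality theorems. First, for an abelian variety $A$ over $F$, the group $H^1(F,A^\vee)$ is the Pontryagin dual of $A(F)$, functorially in $A$ \cite[I.3.4, III.7.8]{Mil}. Second, let $Y$ be a smooth, projective, geometrically connected curve over $F$. Then the pairing
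\[ \big\langle b,\Oo(\textstyle\sum n_xx)\big\rangle=\sum n_x\inv_{F(x)}(b|_x) \]
identifies $\Br(Y)$ with the group of continuous characters of finite order of $\Pic(Y)$. This is due to Lichtenbaum \cite{Lic}, and to Saito \cite[\S9]{Sai} in positive characteristic.

\subsection{Spectral curves and measures}
Let $\Aa=\bigoplus_{i=2}^nH^0(C,D^i)$. Let $\Aa^{\mathrm{sm}}$ be the open set where the spectral cover $\pi\colon Y\to C$ is separable and $Y$ is smooth. For $g\geq2$ and $\deg D\geq2g-2$, it is non-empty unless $n=2=\charac F$. This follows from a dimension count for the curves $t^n+a_{n-1}t+a_n=0$ if $n\geq3$, and $t^2+a_2=0$ if $n=2$.

By the spectral correspondence \cite{BNR}, the relative Picard scheme $\mathbf P\to\Aa^{\mathrm{sm}}$ is the moduli space of rank $n$ Higgs bundles with traceless field. We have
\[ \pi_*\Oo_Y=\bigoplus_{i=0}^{n-1}D^{-i},\qquad \det\pi_*\Ll=\Nm\Ll\otimes D^{-n(n-1)/2}. \]
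The first formula shows that $Y$ is geometrically connected. It also shows that $\pi^*\colon\Pic_C\to\Pic_Y$ is injective on geometric points and on Lie algebras. Its dual $\Nm$ is therefore smooth, and its kernel $\mathcal P$ is an abelian variety. Put $\hat{\mathcal P}=\Pic_Y^0/\Pic_C^0$.

Let $M^L_{\SLn}$ be the fibre of $\det\colon\mathbf P\to\Pic_C$ over $L$. Let $M^e_{\PGLn}$ be the degree $e$ part of $\mathbf P/\Pic_C$. With $L'$ and $e'$ as in Theorem \ref{thm1}, their Hitchin fibres are the $\mathcal P$-torsor $\Nm^{-1}(L')$ and the $\hat{\mathcal P}$-torsor $\Pic_Y^{e'}/\Pic_C^0$.

The scheme $\Pic_Y/\Pic_C$ classifies torsors under $\pi_*\GG_m/\GG_m$ on $C$. So there are exact sequences
\begin{gather}
0\to\Pic(Y)\to\Pic_Y(F)\xrightarrow{\ \alpha\ }\Br(F)\to\Br(Y),\label{seq1}\\
\Pic(Y)\to(\Pic_Y/\Pic_C)(F)\xrightarrow{\ b\ }\Br(C)\xrightarrow{\ \pi^*\ }\Br(Y).\label{seq2}
\end{gather}
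Here $\alpha(x)$ and $b(y)$ are the classes of the gerbes of line bundles lifting $x$ and $y$, both banded by scalars. Both maps are locally constant.

For a point $(E,\theta)$ of $\mathbf P$ there are, in every characteristic, exact sequences
\[ 0\to\pi_*\Oo_Y\to\mathfrak{gl}(E)\to\mathfrak{sl}(E)\otimes D\to\bigoplus_{i=2}^nD^i\to0,\qquad 0\to\mathfrak{sl}(E)\to\mathfrak{gl}(E)\to\Oo_C\to0. \]
Trivialise the scalar endomorphisms and $H^0(C,\Oo_C)$ by $1$. Then
\[ \det T\mathbf P=\delta(\mathfrak{sl}(E))\otimes\det\Lie\Pic_C. \]
The last factor cancels when we pass to the fibre of $\det$, and also when we pass to the quotient by $\Pic_C$. So $\eta(\mathfrak{sl}(E))$ defines measures $\mu_{\mathrm{can}}$ on both $M^L_{\SLn}$ and $M^e_{\PGLn}$.

For a smooth model of $(C,D)$ and choices as in Lemma \ref{integral}, all these constructions take place over $\Oo_F$. The forms then generate the canonical bundles, and for $p\nmid n$ we recover the measures of \cite{Man}. In characteristic zero, the measure on $M^e_{\PGLn}$ is proportional to that of \S\ref{setup}, and the one on its finite \'etale cover is proportional to the pullback. So Proposition \ref{finite} applies to both moduli spaces.

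\begin{lemma}\label{volA}
The measures induced by $\mu_{\mathrm{can}}$ and $da$ on the two fibres over $a\in\Aa^{\mathrm{sm}}(F)$ are translation invariant. If both fibres have an $F$-point, they have the same volume.
\end{lemma}

\begin{proof}
Two line bundles on $Y_{\bar F}$ differ by a divisor which avoids the preimages of $\Sigma_\pm$ and of the branch locus. The corresponding modification changes only root spaces, and these are common to $\mathfrak{gl}(E)$ and $\mathfrak{sl}(E)$. So the computation in Lemma \ref{hecke} applies. After fixing an invariant top form $\omega_C$ on $\Pic_C$, we find that the form induced on $\Pic_Y$ is, up to sign, an invariant form $\omega_Y$.

The measures on the fibres are thus translates of the measures $|\omega_Y/\omega_C|$ on $\mathcal P(F)$ and $\hat{\mathcal P}(F)$. Put $\sigma=\vol\Pic_Y^0(F)/\vol\Pic_C^0(F)$. The exact sequences defining $\mathcal P$ and $\hat{\mathcal P}$ give
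\begin{align*}
\vol\mathcal P(F)&=\sigma\cdot\#\coker\big(\Nm\colon\Pic^0_Y(F)\to\Pic^0_C(F)\big),\\
\vol\hat{\mathcal P}(F)&=\sigma\cdot\#\ker\big(\pi^*\colon H^1(F,\Pic^0_C)\to H^1(F,\Pic^0_Y)\big).
\end{align*}
The two finite groups are dual, since $\Nm$ and $\pi^*$ are dual homomorphisms.
\end{proof}

\subsection{Gerbe functions and duality}
Consider the pairing between $\Pic(C)\oplus\Br(F)[n]$ and $\Br(C)\oplus\ZZ/n$ given by
\[ \big((\Nn,\beta),(b,k)\big)\longmapsto\langle b,\Nn\rangle+k\beta. \]
It identifies the second group with the continuous characters of finite order of the first. Since $\alpha(\Nm x)=n\alpha(x)$, we may define
\begin{align*}
\Xi&=\{(\Nm x,\alpha(x)):x\in\Pic_Y(F),\ n\alpha(x)=0\},\\
\hat\Xi&=\{(b(y),\deg y):y\in(\Pic_Y/\Pic_C)(F)\}.
\end{align*}
The subgroup $\Xi$ is open of finite index, because $\Nm$ is smooth.

\begin{proposition}\label{SYZA}
We have $\hat\Xi=\Xi^\perp$.
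\end{proposition}

\begin{proof}
We first prove orthogonality. Let $x$ and $y$ be as above, with $\Nm x=\Nn\in\Pic(C)$. We use Deligne's pairing $(\,,)$ of line bundles on a relative curve \cite[\S1.3]{Del}. It is a bi-additive functor to line bundles on the base. A scalar $u$ on $\Ll$ acts on $(\Ll,\Ll')$ by $u^{\deg\Ll'}$. There is also a functorial isomorphism $(\Ll,\pi^*\Nn')_Y\simeq(\Nm\Ll,\Nn')_C$.

Let $\mathcal G$ be the fppf $\mu_n$-gerbe over $F$ of line bundles $\Ll$ in the class $x$ with an isomorphism $\Nm\Ll\simeq\Nn$. Its class in $\Br(F)$ is $\alpha(x)$. Let $\mathcal H$ be the stack over $F$ of line bundles on $Y$ lifting $y$. It is the stack of global sections over $C$ of the gerbe $b(y)$, and it is a torsor under the Picard stack of $C$.

Write $\Nn=\Oo(\sum n_zz)$ with closed points $z$ separable over $F$. Then $(\Nn,\Nn')_C=\bigotimes_z\Nm_{F(z)/F}(\Nn'|_z)^{n_z}$. So the pushout of $\mathcal H$ along $(\Nn,-)_C$ is a $\GG_m$-gerbe $\mathcal H'$ over $F$ of class
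\[ \sum n_z\operatorname{cores}_{F(z)/F}(b(y)|_z)=\langle b(y),\Nn\rangle. \]
A local object $\Ll$ of $\mathcal G$ gives an equivariant morphism $(\Ll,-)_Y\colon\mathcal H\to B\GG_m$, that is, a local object of the inverse of $\mathcal H'$. An automorphism $\zeta\in\mu_n$ of $\Ll$ acts on this object by $\zeta^{\deg y}$. Hence $\deg y\cdot\alpha(x)=-\langle b(y),\Nn\rangle$, as required.

Conversely, let $(b,k)\in\Xi^\perp$. For all $\Ll\in\Pic(Y)$ we have $\langle\pi^*b,\Ll\rangle=\langle b,\Nm\Ll\rangle=0$. So $\pi^*b=0$, by duality on $Y$. By \eqref{seq2} we may subtract an element of $\hat\Xi$ and assume that $b=0$.

Let $I$ be the positive generator of $\deg\Pic(Y)$. By duality on $Y$ and \eqref{seq1}, the image of $\alpha$ is cyclic of order $I$. Since $k$ kills its $n$-torsion, $\gcd(I,n)$ divides $k$. So some line bundle on $Y$ has degree $k$ modulo $n$, and $(0,k)\in\hat\Xi$.
\end{proof}

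\subsection{The mirror symmetry identity}

\begin{theorem}\label{typeA}
Let $F$ be any non-archimedean local field, $n\geq2$, $L\in\Pic(C)$ and $e\in\ZZ$. For every integrable $\Omega\subset\Aa(F)$,
\[ \int_{M^L_{\SLn}(\Omega)}f_\alpha^{e'}\ \mu_{\mathrm{can}}=\int_{M^e_{\PGLn}(\Omega)}\ee(-\langle b,L'\rangle)\ \mu_{\mathrm{can}}. \]
\end{theorem}

\begin{proof}
We compare the fibres over $a\in\Aa^{\mathrm{sm}}(F)$. If neither has an $F$-point, there is nothing to prove. If both have one, Proposition \ref{SYZA} shows that the two integrands are the same constant, and Lemma \ref{volA} applies.

Suppose that only the $\SLn$-fibre has an $F$-point. Assume that the character $e'\alpha$ of $\mathcal P(F)$ is trivial. Then the character $e'$ of $\Br(F)[n]$ kills $\Xi\cap\Br(F)[n]$, so it extends to some $(b,e')\in\Xi^\perp=\hat\Xi$. This gives an $F$-point of the $\PGLn$-fibre, a contradiction. So the character is non-trivial and the integral vanishes.

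Suppose that only the $\PGLn$-fibre has an $F$-point. Then $L'$ is not in the projection of $\Xi$ to $\Pic(C)$. So there is $(b,0)\in\Xi^\perp=\hat\Xi$ with $\langle b,L'\rangle\neq0$. Thus $y\mapsto\langle b(y),L'\rangle$ is a non-trivial character of $\hat{\mathcal P}(F)$, and the integral vanishes.
\end{proof}

\begin{remark}[Comparison with the tame case]\label{compare}
Take the hypotheses of \cite{Man} and $\Omega=\Aa(\Oo_F)$. As explained there, $M(\Omega)$ and the set $M(\Oo_F)^\sharp$ used there agree up to a null set. Our $L'$ and $e'$ agree with the shifted data of \cite{Man} modulo $n$.

Write $L'=N^{d'}\otimes L_0$, with $\deg N=1$ and $\deg L_0=0$. Then
\[ \ee(-\langle b,L'\rangle)=\ee(-\langle b,N\rangle)^{d'}\cdot\ee(-\langle b,L_0\rangle). \]
The gerbe $\alpha_N$ of \cite{Man} is obtained by rigidifying line bundles along $N$, so it is the pushout of $\mathcal H$ along $(N,-)_C$. Up to sign conventions, the first factor is therefore $f_{\alpha_N}^{d'}$. The second is the function $f_L$, which depends only on $L_0$ modulo $n$-th powers.
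\end{remark}

\begin{remark}[The normalisation at wild primes]
In \cite{GWZa,Man}, the form on $\mathcal P$ is pulled back along the isogeny $\mathcal P\to\hat{\mathcal P}$. Since $\Nm\circ\pi^*=n$, that form is $\pm n^g$ times the canonical one. With it, the two sides of Theorem \ref{typeA} would differ by the factor $|n|^g$. For $g\geq1$, this factor is $1$ exactly when the residue characteristic does not divide $n$.
\end{remark}

\end{document}
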